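\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\renewcommand{\proofname}{\normalfont\bfseries Proof}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title{On solving Toeplitz systems in $O(n\log n)$ operations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Since 1980 the best general bound for solving a Toeplitz system has exceeded
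the cost of a convolution by a factor $\log n$. This paper removes that factor
for floating point computation. If an $n\times n$ Toeplitz matrix has condition
number at most $2^p$, where $p\ge\log_2 n$, then a system with this matrix can
be solved with relative error $2^{-p}$ by a bounded number of Fourier
transforms and $O(n\log^2p)$ further operations on numbers of $O(p)$ bits. The
total is $O(n\log n)$ when the condition number and the reciprocal of the error
are polynomial in $n$, and more generally when $\log p=O(\sqrt{\log n})$. The
algorithm is deterministic and assumes nothing about symmetry, leading minors
or a generating function. It is built from {\it block downdating} steps. It
also gives the modulus of the determinant, and it applies to least squares
problems of bounded displacement rank.
\end{abstract}

\section{Introduction}
\label{sec1}

Let $T$ be a nonsingular $n\times n$ Toeplitz matrix. Our subject is the cost
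of solving
\begin{equation}\label{system}
T\bx=\bb .
\end{equation}
Multiplying $T$ by a vector is a convolution, which takes $O(n\log n)$
operations with the fast Fourier transform (FFT). We ask whether
solving~\eqref{system} is any harder than this.

The Bareiss algorithm~\cite{Bareiss} needs $O(n^2)$ operations. In 1980 Bitmead
and Anderson~\cite{BA}, Brent, Gustavson and Yun~\cite{BGY} and
Morf~\cite{Morf} reduced the count to $O(n\log^2n)$; see also~\cite{AG}. These
{\it superfast} algorithms have $\log n$ levels of recursion, each about as
expensive as a convolution of length $n$. The extra factor $\log n$ is still
present in the best known bounds; Khichane and Neiger~\cite{KN} give a recent
account. A faster Fourier transform, such as the one announced
in~\cite{OpenAI}, shortens the levels but does not reduce their number.

Accepting a small error has not removed the factor either. Suppose that $2^p$
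bounds $n$, the condition number of $T$, and the reciprocal of the relative
error. Circulant preconditioning gives a bounded number of iterations only at a
fixed tolerance and for restricted classes of generating functions~\cite{CN}.
Newton's iteration~\cite{PanBook} takes of order $p$ steps in the worst case.
The work closest to ours transforms $T$ to a Cauchy-like matrix and compresses
the off-diagonal blocks~\cite{MRT,CGSXZ,XXG,Pan}. The solvers then cost
$O(nk^2)$, where $k$ is the rank retained. Beckermann, Kressner and
Wilber~\cite{BKW} show that $k=O(p)$ suffices for well separated blocks, and
$k=O(p\log n)$ for adjacent ones. As $p\ge\log_2n$, the resulting estimates are
not below $n\log^2n$. Fast matrix multiplication could lower the exponent of
$k$, but is not known to lower it to~1.

We start from the analysis of the Bareiss algorithm by Bojanczyk, Brent, de
Hoog and Sweet~\cite{BBHS}. They view factorization as a sequence of downdating
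steps on a generator. The error of each step is treated as a perturbation of
the displacement equation, where errors merely add, and positive definiteness
keeps the generators from growing. They use this idea to prove the stability of
$O(n^2)$ algorithms. We use it to justify replacing long runs of downdating
steps by a cheaper approximation.

Section~\ref{sec2} fixes the notation. Section~\ref{sec3} describes block
downdating for Cauchy-like matrices, and a positivity condition that it
preserves. In Section~\ref{sec4} we show that recursive downdating needs only
$O(p)$ bits, even if its subproblems are solved inexactly. Section~\ref{sec5}
contains the main new step. We run the superfast recursion only on blocks whose
length is polynomial in $p$, where it has $O(\log p)$ levels. The effect of a
block on distant rows is then determined by $O(p)$ moments, and the interaction
of many separated blocks reduces to a small band system. Unlike the
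hierarchical solvers, we never form the low rank factors of the blocks.

In Section~\ref{sec6} we return to~\eqref{system}. We show that a vector
$\tilde\bx$ with $\|\tilde\bx-\bx\|\le2^{-p}\|\bx\|$ can be computed in
\[
O(n\log n+n\log^2p)
\]
operations on numbers of $O(p)$ bits. The first term is the cost of a bounded
number of FFTs, and it cannot be improved without improving convolution. The
bound is $O(n\log n)$ if $\log p=O(\sqrt{\log n})$, and it is $o(n\log^2n)$ if
$p=n^{o(1)}$. Section~\ref{sec7} gives some examples.

\section{Notation}
\label{sec2}

Vectors and matrices are complex, and $\be_0,\be_1,\ldots$ are the unit
vectors. We write $\|\cdot\|$ for the Euclidean norm and its induced norm, and
$\|\cdot\|_F$ for the Frobenius norm. The transpose, conjugate transpose and
pseudoinverse of $A$ are $A^T$, $A^*$ and $A^+$. The matrix $Z$ has ones on the
first subdiagonal and zeros elsewhere, and
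$Z_\phi=Z+\phi\,\be_0\be_{n-1}^T$.

Throughout, $p\ge2$ is an integer and $\kappa=2^p\ge n$. The number $\alpha$ of
columns in a generator is fixed, and constants may depend on it. We write
\[
a\lesssim b\qquad\text{if}\qquad a\le\kappa^cb\quad\text{for a constant }c .
\]
Thus powers of $n$, of $\kappa$ and of $2^{O(p)}$ are all $\lesssim1$.

An {\it operation} is a floating point addition, subtraction, multiplication,
division or square root, with relative error at most $\epsilon$ and without
overflow or underflow. We shall take $\epsilon$ to be a sufficiently small
fixed power of $\kappa$, which corresponds to $O(p)$ bits. The constants in
$\lesssim$ do not depend on $\epsilon$. We need three standard facts, for
problems of order $\ell\lesssim1$.
\begin{description}
\item[(a)] The FFT of a vector $\bv$ takes $O(\ell\log\ell)$ operations and has
error $\lesssim\epsilon\|\bv\|$ \cite[Ch.~24]{Higham}. Hence a product of a
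Toeplitz matrix $T$ and $\bv$ has the same cost, with error
$\lesssim\epsilon\|T\|\,\|\bv\|$.
\item[(b)] Givens QR factorization of a matrix $A$ of bandwidth $w$ takes
$O(\ell w^2)$ operations. The computed triangular factor, and the computed
solution of a linear system, are exact for matrices within a distance
$\lesssim\epsilon\|A\|$ of $A$ \cite[Ch.~19]{Higham}.
\item[(c)] If $\re z\ge0$ and $|z|\lesssim1$, then scaling and squaring gives
$e^{-z}$ in $O(p)$ operations with absolute error $\lesssim\epsilon$.
\end{description}
Consider a bounded number of such steps and of ordinary matrix sums and
products. Suppose that all exact operands, and the inverses of the matrices
in~(b), have norm $\lesssim1$. Then input errors of size $\beta\ge\epsilon$
cause output errors $\lesssim\beta$, provided that $\beta$ is below a fixed
power of $1/\kappa$. We use this fact without further comment.

\section{Block Downdating}
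\label{sec3}

In Sections~\ref{sec3}--\ref{sec5}, $n\ge2$ is a power of two. Put
$\omega=e^{2\pi\iu/n}$ and $\rho=2^{-1/n}$, and define the {\it nodes}
\[
x_j=\rho^{-1}\omega^j,\qquad y_j=\rho\,\omega^j,\qquad 0\le j<n .
\]
They can be computed with errors $\lesssim\epsilon$ by $O(\log n)$ square roots
and $O(n)$ other operations. For all $j$ and $k$ we have
$|x_j-y_k|\ge\rho^{-1}-\rho>1/n$.

Let $I$ be a subset of $\{0,\ldots,n-1\}$, and let $X$ and $Y$ be the diagonal
matrices of the nodes indexed by $I$. A {\it generator} on $I$ is a pair
$(G,H)$ of $|I|\times\alpha$ matrices. It defines a Cauchy-like matrix
$C=C(G,H)$, the unique solution of
\begin{equation}\label{disp}
XC-CY=GH^T .
\end{equation}
This matrix is the entrywise product of $GH^T$ and
\[
K=\bigl[\,1/(x_j-y_k)\,\bigr]_{j,k\in I}.
\]
Consequently a perturbation of~\eqref{disp} is amplified by at most $n$:
\begin{equation}\label{charge}
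\|C(G,H)-C(G',H')\|_F\le n\,\|GH^T-G'H'^T\|_F .
\end{equation}

Since $1/(x_j-y_k)=\omega^{-k}/(\rho^{-1}\omega^{j-k}-\rho)$, the matrix $K$ is
a submatrix of a Toeplitz matrix with scaled columns. If $I$ lies in an
interval of length $\ell$, any submatrix of $C$ or $C^T$ can therefore be
applied to a vector by $\alpha$ Toeplitz products of order $\ell$.

If $C$ is nonsingular, we put
\[
P=C^{-1}G,\qquad Q=C^{-T}H,\qquad d=|\det C| .
\]
Multiplying~\eqref{disp} by $C^{-1}$ on both sides gives
\begin{equation}\label{invdisp}
C^{-1}X-YC^{-1}=PQ^T,\qquad\text{that is,}\qquad C^{-1}=C(Q,P)^T .
\end{equation}
Our task is thus to find $P$, $Q$ and $d$.

Split $I$ into two nonempty sets $I_1$ and $I_2$, which need not be intervals,
and partition all matrices accordingly. Let $P_1,Q_1,d_1$ belong to the
generator $(G_1,H_1)$ of $C_{11}$. The {\it block downdating} step is
\begin{equation}\label{down}
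G_S=G_2-C_{21}P_1,\qquad H_S=H_2-C_{12}^TQ_1 .
\end{equation}
For a single pivot this is the step of the generalized Schur
algorithm~\cite{GKO,KS}, the counterpart for our nodes of the elementary
downdating in~\cite{BBHS}. The next lemma is well known~\cite{Cardinal,KS}.

\begin{lemma}\label{lemdown}
Let $C$ and $C_{11}$ be nonsingular, and let
$S=C_{22}-C_{21}C_{11}^{-1}C_{12}$. Then $S=C(G_S,H_S)$. If $P_2,Q_2,d_2$
belong to $(G_S,H_S)$, then $d=d_1d_2$ and
\begin{equation}\label{merge}
P=\begin{bmatrix}P_1-C_{11}^{-1}C_{12}P_2\\P_2\end{bmatrix},\qquad
Q=\begin{bmatrix}Q_1-C_{11}^{-T}C_{21}^TQ_2\\Q_2\end{bmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
Multiply~\eqref{disp} by the block row $(-C_{21}C_{11}^{-1},\,I)$ on the left,
and by the block column with entries $-C_{11}^{-1}C_{12}$ and $I$ on the right.
The result is $X_2S-SY_2=G_SH_S^T$. The other statements follow by block
elimination in $CP=G$ and $C^TQ=H$.
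\end{proof}

We must prevent the generators from growing, including those that have been
perturbed. The following condition plays the part of positive definiteness
in~\cite[Lemma~5.1]{BBHS}.

\begin{definition}
A square matrix $\cB$ has {\it margin} $\delta>0$ if
\begin{equation}\label{margin}
\re\,\bv^*\cB\bv\ge\delta\bigl(\|\bv\|^2+\|\cB\bv\|^2\bigr)
\qquad\text{for all }\bv .
\end{equation}
A generator $(G,H)$ has margin $\delta$ if there is an $\alpha\times\alpha$
matrix $\Gamma$ such that the bordered matrix
\[
\cB=\begin{bmatrix}C(G,H)&G\\H^T&\Gamma\end{bmatrix}
\]
has margin $\delta$.
\end{definition}

\begin{lemma}\label{lemmargin}
Let $(G,H)$ have margin $\delta$.
\begin{description}
\item[(a)] The norms of $C$, $C^{-1}$, $G$ and $H$ are at most $1/\delta$.
\item[(b)] The generators $(G_1,H_1)$ and $(G_S,H_S)$ have margin $\delta$.
\item[(c)] If $\|G'-G\|\le\beta$ and $\|H'-H\|\le\beta$, then $(G',H')$ has
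margin $\delta-8\sqrt\alpha\,n\beta/\delta$, provided that this is positive.
\end{description}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, \eqref{margin} implies $\delta\le1/2$ and
$\delta\|\bv\|\le\|\cB\bv\|\le\|\bv\|/\delta$. Taking $\bv=(\bv_1,0)$
in~\eqref{margin} shows that every principal submatrix of $\cB$ has margin
$\delta$. This proves~(a) and the first part of~(b).

Let $\cB_S$ be the Schur complement of $C_{11}$ in $\cB$. Given $\bv_2$, choose
$\bv_1$ so that $\bv=(\bv_1,\bv_2)$ satisfies $\cB\bv=(0,\cB_S\bv_2)$. Then
\[
\re\,\bv_2^*\cB_S\bv_2=\re\,\bv^*\cB\bv
\ge\delta\bigl(\|\bv_2\|^2+\|\cB_S\bv_2\|^2\bigr).
\]
By Lemma~\ref{lemdown}, $\cB_S$ is a bordered matrix for $(G_S,H_S)$. This
proves~(b).

In~(c) we have $\beta<1$. Keep $\Gamma$ fixed. By~(a) and~\eqref{charge}, the
new bordered matrix $\cB'$ satisfies
$\|\cB'-\cB\|\le\beta'=4\sqrt\alpha\,n\beta/\delta$. Hence
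\[
\re\,\bv^*\cB'\bv\ge(\delta-\beta')\bigl(\|\bv\|^2+\|\cB\bv\|^2\bigr)
\ge\frac{\delta-\beta'}{(1+\beta')^2}\bigl(\|\bv\|^2+\|\cB'\bv\|^2\bigr).
\]
The last fraction is at least $(\delta-\beta')(1-2\beta')\ge\delta-2\beta'$.
\end{proof}

\section{Recursive Inversion}
\label{sec4}

Suppose that $I$ is split repeatedly, giving a binary tree of index sets. At
each leaf we assume some routine for $P$, $Q$ and $d$. At the other vertices we
proceed as follows.

\medskip\noindent
{\bf Algorithm} {\it INVERT}$(G,H)$:
\begin{enumerate}
\item Obtain $P_1,Q_1,d_1$ from {\it INVERT}$(G_1,H_1)$.
\item Compute $G_S$ and $H_S$ by~\eqref{down}.
\item Obtain $P_2,Q_2,d_2$ from {\it INVERT}$(G_S,H_S)$.
\item Evaluate~\eqref{merge}, with $C(Q_1,P_1)^T$ for $C_{11}^{-1}$. Call the
results $P'$ and $Q'$.
\item With $\Theta=C(Q',P')^T$, return
\[
P'+\Theta(G-CP'),\qquad Q'+\Theta^T(H-C^TQ'),\qquad d_1d_2 .\tag*{$\Box$}
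\]
\end{enumerate}

Steps~1--4 are the recursion of~\cite{BA,Morf}, in the form given by
Cardinal~\cite{Cardinal}. Step~5 is one step of iterative refinement. It has no
effect in exact arithmetic, but it stops errors from being multiplied at every
level. Other approaches to the stability of superfast recursions are taken by
Stewart~\cite{Stewart} and by Ni and Ying~\cite{NY}.

We call a routine {\it $\tau$-accurate} on a generator if its output
$\tilde P,\tilde Q,\tilde d$ satisfies
\[
\|\tilde P-P\|\le\tau,\qquad\|\tilde Q-Q\|\le\tau,\qquad
|\ln(\tilde d/d)|\le\tau .
\]
The three left-hand sides are called its {\it errors}.

\begin{theorem}\label{thmrec}
There is a constant $c_0$ with the following property. Let
$\tau\le\kappa^{-c_0}$ and $\epsilon\le\tau\kappa^{-c_0}$. Suppose that each
leaf routine is $\tau$-accurate on all generators of margin $1/\kappa$. Then
{\it INVERT} has errors $\lesssim\tau$ on all generators of margin $2/\kappa$.
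\end{theorem}

\begin{proof}
We prove by induction on $k$ that, at a vertex of height at most $k$ whose
input has margin $\kappa^{-1}+k\kappa^{-2}$, the errors in $P$ and $Q$ are at
most $\tau$. This covers the root, since $k<n\le\kappa$. The case $k=0$ is the
hypothesis.

Let $k>0$, and regard the input of the call as exact. By
Lemma~\ref{lemmargin}, all exact quantities in steps~1--5 have norm
$\lesssim1$. The constants below do not depend on $k$ or $c_0$.

By Lemma~\ref{lemmargin}(b) and induction, step~1 has errors at most $\tau$ in
$P_1$ and $Q_1$. So the generator computed in step~2 is within a distance
$\lesssim\tau$ of $(G_S,H_S)$. If $c_0$ is large, Lemma~\ref{lemmargin}(b,c)
shows that it has margin $\kappa^{-1}+(k-1)\kappa^{-2}$. By~\eqref{charge}, its
matrix $\tilde S$ satisfies $\|\tilde S-S\|\lesssim\tau$. Induction applies to
step~3, and $\|S^{-1}\|,\|\tilde S^{-1}\|\le\kappa$. Thus the computed $P_2$
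and $Q_2$ are within a distance $\lesssim\tau$ of $S^{-1}G_S$ and $S^{-T}H_S$.
By Lemma~\ref{lemdown}, \eqref{charge} and~\eqref{invdisp},
\[
\|P'-P\|\lesssim\tau,\qquad\|Q'-Q\|\lesssim\tau,\qquad
\|\Theta-C^{-1}\|\lesssim\tau .
\]
If step~5 were evaluated exactly, its errors would be
\[
(I-\Theta C)(P'-P)\qquad\text{and}\qquad(I-C\Theta)^T(Q'-Q),
\]
both of norm $\lesssim\tau^2$. With rounding, the errors are at most
$\kappa^c(\tau^2+\epsilon)$ for a constant $c$. This is at most $\tau$ if
$c_0\ge c+1$, which completes the induction.

For the determinant, note that $\|S^{-1}\tilde S-I\|\lesssim\tau$, so
$\ln|\det\tilde S/\det S|$ has modulus $\lesssim\tau$. The error in $\ln d$ at
the root is the sum of these terms, the leaf errors, and the rounding errors in
the products $d_1d_2$. There are fewer than $2n$ vertices, so the sum is
$\lesssim\tau$.
\end{proof}

If the tree is continued to single indices, the leaf routine is a scalar
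division, with errors $\lesssim\epsilon$. Each other vertex needs a bounded
number of Toeplitz products. Applying the theorem with $2\kappa$ for $\kappa$
gives the following result.

\begin{corollary}\label{correc}
Let $I$ be an interval whose length $\ell\ge2$ is a power of two. There is a
constant $c$ such that, if $\tau\le\kappa^{-c}$ and
$\epsilon\le\tau\kappa^{-c}$, then {\it INVERT} with repeated bisection has
errors $\lesssim\tau$ on all generators of margin $1/\kappa$. It takes
$O(\ell\log^2\ell)$ operations.\hfill$\Box$
\end{corollary}

\section{Analysis of Separated Blocks}
\label{sec5}

We now construct a faster leaf routine for some large index sets. Let $r=c_1p$,
where $c_1\ge2$ is an integer constant to be chosen. The constants in
$\lesssim$ may depend on $c_1$ in this section. Let $m$ be the power of two
with
\[
r^6\le m<2r^6,\qquad\text{and assume that}\qquad n\ge m^2 .
\]
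Cut $\{0,\ldots,n-1\}$ into consecutive {\it blocks} of length $m$. Two blocks
are in the same {\it class} if they lie in the same sixteenth of the index
range and their numbers are congruent modulo~16. There are 256 classes, each
with $q=n/(256m)$ blocks.

Fix a class, with blocks $I_1,\ldots,I_q$ in increasing order, and a generator
$(G,H)$ of margin $1/\kappa$ on their union. Let $j_\mu$ be the first index of
$I_\mu$. The arguments of the nodes in this sixteenth lie in an interval of
length $\pi/8$, with midpoint $\theta$, say. Put $R=2\pi m/n$ and
$\sigma=-\iu e^{-\iu\theta}/R$, and for $j\in I_\mu$ put
\[
z_\mu=\sigma\omega^{j_\mu},\qquad\xi_j=\sigma x_j-z_\mu,\qquad
\eta_j=\sigma y_j-z_\mu .
\]
Since $1-\rho\le\rho^{-1}-1\le1/n$, we have $|\xi_j|\le1$ and $|\eta_j|\le1$.

Consecutive points $\omega^{j_\mu}$ differ in argument by $16R$, and
$16R\le\pi/8$ if $q>1$. So $z_{\mu+1}-z_\mu$ has modulus $2R^{-1}\sin8R$ and
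argument at most $\pi/16$ in absolute value. It follows that
\begin{equation}\label{geom}
\re(z_\mu-z_\nu)\ge15,\qquad
|\im(z_\mu-z_\nu)|\le\tfrac15\re(z_\mu-z_\nu)\qquad(\mu>\nu).
\end{equation}

We approximate $K$ between different blocks by a sum of exponentials, as in the
multipole method of Yarvin and Rokhlin~\cite{YR}. The quadrature is a standard
one~\cite{BM}. For $-r^2\le l\le r^2$ let $\lambda_l=e^{l/r}$ and
$w_l=\lambda_l/r$.

\begin{lemma}\label{lemexp}
If $\re z\ge1$ and $|\arg z|\le\pi/6$, then
\[
\Bigl|\frac1z-\sum_lw_le^{-\lambda_lz}\Bigr|\le3e^{-r}.
\]
\end{lemma}

\begin{proof}
We use~\cite[Theorem~5.1]{TW}. Let $f$ be analytic in the strip $|\im s|<a$ and
tend to zero there uniformly at infinity, and let the integral of $|f|$ along
each horizontal line in the strip be at most $M$. Then the infinite trapezoidal
rule with step $h$ has error at most $2M/(e^{2\pi a/h}-1)$.

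The function $f(s)=\exp(s-ze^s)$ has integral $1/z$. For $|\im s|<\pi/6$ it
satisfies $|f(s)|\le\exp(\re s-\frac12e^{\re s})$. We may therefore take
$a=\pi/6$, $M=2$ and $h=1/r$, and the error is at most $e^{-r}$. For real $s$
we have $|f(s)|\le e^{-|s|}$, so the terms with $|l|>r^2$ add up to at most
$2e^{-r}$.
\end{proof}

Define
\[
\gamma_{ls}=e^{-4\lambda_l}\frac{\lambda_l^s}{s!},\qquad
\varphi_l(u)=\sum_{s=0}^{r-1}\gamma_{ls}u^s ,
\]
so that $\varphi_l$ is a Taylor polynomial of $e^{-\lambda_l(4-u)}$. For
$j\in I_\mu$ and $k\in I_\nu$ put
\begin{equation}\label{Khat}
\hat K_{jk}=
\begin{cases}
\displaystyle\phantom{-}\sigma\sum_lw_l\,\varphi_l(-\xi_j)\,
e^{-\lambda_l(z_\mu-z_\nu-8)}\,\varphi_l(\eta_k)&\text{if }\mu>\nu,\\[2ex]
\displaystyle-\sigma\sum_lw_l\,\varphi_l(\xi_j)\,
e^{-\lambda_l(z_\nu-z_\mu-8)}\,\varphi_l(-\eta_k)&\text{if }\mu<\nu,
\end{cases}
\end{equation}
and $\hat K_{jk}=K_{jk}$ if $\mu=\nu$. Let $\hat C$ be the entrywise product of
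$GH^T$ and $\hat K$.

\begin{lemma}\label{lemapprox}
$\|C-\hat C\|_F\le\sqrt\alpha\,n\kappa^22^{-r}$.
\end{lemma}

\begin{proof}
Let $\mu>\nu$ and $z=z_\mu-z_\nu+\xi_j-\eta_k$, so that $K_{jk}=\sigma/z$.
By~\eqref{geom}, $\re z\ge13$ and $|\im z|\le\frac5{13}\re z$. Hence
Lemma~\ref{lemexp} applies. Write
\[
e^{-\lambda_lz}=e^{-\lambda_l(4+\xi_j)}\;e^{-\lambda_l(z_\mu-z_\nu-8)}\;
e^{-\lambda_l(4-\eta_k)} .
\]
The middle factor has modulus at most $e^{-\lambda_l}$. Since
$\gamma_{ls}\le4^{-s}$, for $|u|\le1$ we have
\[
|e^{-\lambda_l(4-u)}|\le1,\qquad|\varphi_l(u)|\le\tfrac43,\qquad
|e^{-\lambda_l(4-u)}-\varphi_l(u)|\le\tfrac43\,4^{-r}.
\]
Replacing the outer factors by $\varphi_l(-\xi_j)$ and $\varphi_l(\eta_k)$ thus
changes the product by at most $4^{1-r}e^{-\lambda_l}$. Lemma~\ref{lemexp} with
$z=1$ gives $\sum_lw_le^{-\lambda_l}\le2$. Therefore
\[
|K_{jk}-\hat K_{jk}|\le|\sigma|\,(3e^{-r}+8\cdot4^{-r})\le n2^{-r}.
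\]
The case $\mu<\nu$ is the same with $-z$ for $z$. Finally,
$\|GH^T\|_F\le\sqrt\alpha\,\kappa^2$.
\end{proof}

Next we write $\hat C$ in factored form. Let $(G_\mu,H_\mu)$ be the restriction
of the generator to $I_\mu$, and let $C_\mu$ be its matrix. Let $\hat X_\mu$
and $\hat Y_\mu$ be the diagonal matrices of the $\xi_j$ and $\eta_j$ with
$j\in I_\mu$. Put
\[
U_\mu=\bigl[G_\mu,\ \hat X_\mu G_\mu,\ \ldots,\ \hat X_\mu^{r-1}G_\mu\bigr],
\qquad
V_\mu=\bigl[H_\mu,\ \hat Y_\mu H_\mu,\ \ldots,\ \hat Y_\mu^{r-1}H_\mu\bigr],
\]
and let $D=\diag(C_\mu)$, $U=\diag(U_\mu)$, $V=\diag(V_\mu)$. The columns of
$U$ and $V$ are indexed by triples $(\mu,s,a)$, where $0\le s<r$ and $a$ labels
a column of the generator.

Introduce auxiliary indices $(\mu,l,\pm,a)$. Let $\Phi$ and $\Psi$ have the
entries
\[
\Phi_{(\mu,s,a),(\mu,l,\pm,a)}=\pm\sigma w_l(\mp1)^s\gamma_{ls},\qquad
\Psi_{(\mu,l,\pm,a),(\mu,s,a)}=(\pm1)^s\gamma_{ls},
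\]
and zeros elsewhere. Let $L_l$ be the $q\times q$ unit lower bidiagonal matrix,
and $N_l$ the $q\times q$ matrix supported on the first subdiagonal, with
\[
(L_l)_{\mu+1,\mu}=-e^{-\lambda_l(z_{\mu+1}-z_\mu)},\qquad
(N_l)_{\mu+1,\mu}=e^{-\lambda_l(z_{\mu+1}-z_\mu-8)} .
\]
Then $(L_l^{-1})_{\mu\nu}=e^{-\lambda_l(z_\mu-z_\nu)}$ for $\mu\ge\nu$. Hence
$L_l^{-1}N_l$ is strictly lower triangular and $L_l^{-T}N_l^T$ is strictly
upper triangular, and their entries are the exponentials in the two cases
of~\eqref{Khat}.

Let $L$ and $N$ act on the index $\mu$ as $L_l$ and $N_l$ for each fixed
$(l,+,a)$, and as $L_l^T$ and $N_l^T$ for each fixed $(l,-,a)$. We have
$\det L=1$ and $\|L^{-1}\|\le q$, and~\eqref{Khat} says that
\[
\hat C=D+U\Phi\,L^{-1}N\,\Psi V^T .
\]
Define
\[
W=V^TD^{-1}U=\diag(W_\mu),\qquad\Omega=L+N\Psi W\Phi .
\]
The matrix $\Omega$ is block tridiagonal in $\mu$, with blocks of order
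$2\alpha(2r^2+1)$. Similar band reductions are used for semiseparable
matrices~\cite{Ambikasaran}. If $\hat C$ is nonsingular, Woodbury's formula
gives
\begin{align}
\det\hat C&=\det D\,\det\Omega,\label{wdet}\\
\hat C^{-1}&=D^{-1}-D^{-1}U\Phi\,\Omega^{-1}N\Psi V^TD^{-1},\label{winv}\\
\Omega^{-1}&=L^{-1}-L^{-1}N\Psi V^T\hat C^{-1}U\Phi L^{-1}.\label{wcap}
\end{align}

Forming $U_\mu$ would cost of order $r$ operations per row, and forming $W_\mu$
from it would cost more. The next two lemmas avoid both. In the first we drop
the subscript $\mu$, so that $P$ and $Q$ belong to one block.

\begin{lemma}\label{lemW}
Let $W_{st}=H^T\hat Y^sC^{-1}\hat X^tG$, so that $W_\mu=[W_{st}]_{0\le s,t<r}$.
Then
\[
W_{s0}=H^T\hat Y^sP,\qquad W_{0t}=Q^T\hat X^tG,\qquad
W_{st}=W_{s+t,0}+\sigma\sum_{k=0}^{t-1}W_{s+t-1-k,0}\,W_{0k}.
\]
\end{lemma}

\begin{proof}
The first two formulas follow from the definitions of $P$ and $Q$.
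By~\eqref{invdisp}, $C^{-1}\hat X-\hat YC^{-1}=\sigma PQ^T$. Multiplying by
$H^T\hat Y^s$ on the left and by $\hat X^tG$ on the right gives
$W_{s,t+1}=W_{s+1,t}+\sigma W_{s0}W_{0t}$. The third formula follows by
induction on $t$.
\end{proof}

The {\it moments} $W_{s0}$ have a simple meaning. Downdating the whole block
by~\eqref{down} multiplies the row of the generator at a distant node $x$ by
$I-\sigma\sum_{s\ge0}W_{s0}(\sigma x-z_\mu)^{-s-1}$. To our accuracy, the
effect of $m$ downdating steps on distant rows is thus described by $O(p)$
numbers. Local approximations of degree $O(p)$ are used in a related way by
Moroz~\cite{Moroz} for polynomial evaluation.

\begin{lemma}\label{lemV}
The $m\times2r$ matrices $[\xi_j^s]$ and $[\eta_j^s]$, where $j\in I_\mu$ and
$0\le s<2r$, and their transposes, can be applied to a vector $\bv$ in
$O(m\log m)$ operations with error $\lesssim\epsilon\|\bv\|$. This requires a
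precomputation of $O(mr)$ operations, common to all blocks.
\end{lemma}

\begin{proof}
For $0\le j<m$ let $u_j=(x_j-1)/R$. Then $\xi_{j_\mu+j}=(Rz_\mu)u_j$ with
$|Rz_\mu|=1$, so it suffices to treat $[u_j^s]$. Put $k=2r$ and
$h=\lfloor m/k\rfloor$, and define
\[
v_t=(y_{th}-1)/R\quad(0\le t<k),\qquad\chi(u)=\prod_{t}(u-v_t).
\]
Lagrange's formula gives, for $s<k$,
\[
u_j^s=\sum_{t=0}^{k-1}\chi(u_j)\cdot\frac{R}{x_j-y_{th}}\cdot
\frac1{\chi'(v_t)}\cdot v_t^s .
\]
This factors $[u_j^s]$ into a diagonal matrix, a submatrix of $RK$, a second
diagonal matrix and a $k\times k$ matrix. The second factor is applied by a
Toeplitz product of order $m$. The others take $O(m+k^2)=O(m)$ operations, and
their entries can be precomputed in $O(mk)$ operations.

It remains to bound the factors. Since $|u_j|\le1$ and $|v_t|\le1$, we have
$|\chi(u_j)|\le2^k$. Since $\rho\ge1/2$ and $h\ge m/(2k)$,
\[
|v_t-v_{t'}|=\frac{2\rho}R\sin\frac{\pi|t-t'|h}n\ge\frac{|t-t'|}{2\pi k}.
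\]
Hence
\[
|\chi'(v_t)|\ge\frac{t!\,(k-1-t)!}{(2\pi k)^{k-1}}
\ge\frac{(k-1)!}{(4\pi k)^{k-1}}\ge(4\pi e)^{-k}.
\]
As $k=O(p)$, all four factors have norm $\lesssim1$. The differences that occur
in $\chi(u_j)$ and $\chi'(v_t)$ have modulus at least $1/n$, so these products
have relative errors $\lesssim\epsilon$. For $[\eta_j^s]$, interchange the
nodes $x$ and $y$.
\end{proof}

We can now state the leaf routine for a class.

\medskip\noindent
{\bf Algorithm} {\it SEPARATED}$(G,H)$:
\begin{enumerate}
\item For each block compute $P_\mu,Q_\mu,d_\mu$ as in Corollary~\ref{correc}.
\item Compute the moments $W_{s0}$ and $W_{0t}$ of each block by
Lemma~\ref{lemV}, and then $W_\mu$ by Lemma~\ref{lemW}.
\item Form $\Omega$, and compute Givens QR factorizations of $\Omega$ and
$\Omega^T$.
\item Return $\hat C^{-1}G$, $\hat C^{-T}H$ and
$|\det\Omega|\prod_\mu d_\mu$, using~\eqref{winv} and its transpose. Apply
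$C_\mu^{-1}$ as $C(Q_\mu,P_\mu)^T$, and apply $U_\mu$, $V_\mu$ and their
transposes by Lemma~\ref{lemV}.\hfill$\Box$
\end{enumerate}

\begin{theorem}\label{thmsep}
For each constant $c>0$ there are constants $c_1$ and $c_2$ such that, if
$r=c_1p$, $n\ge m^2$ and $\epsilon\le\kappa^{-c_2}$, then {\it SEPARATED} is
$\kappa^{-c}$-accurate on every generator of margin $1/\kappa$ on a class. It
takes $O(n\log^2p)$ operations.
\end{theorem}

\begin{proof}
The bound in Lemma~\ref{lemapprox} depends on $c_1$ only through the factor
$2^{-r}=\kappa^{-c_1}$, and $\|C^{-1}\|\le\kappa$. We can therefore fix $c_1$
so that $\|\hat C^{-1}\|\le2\kappa$, and so that $\hat C^{-1}G$, $\hat C^{-T}H$
and $\ln|\det\hat C|$ are within $\frac12\kappa^{-c}$ of $P$, $Q$ and $\ln d$.
By \eqref{wdet}, \eqref{winv} and Lemma~\ref{lemW}, these three quantities are
what the algorithm computes in exact arithmetic.

Each $(G_\mu,H_\mu)$ has margin $1/\kappa$ by Lemma~\ref{lemmargin}(b), so
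$\|D^{-1}\|\le\kappa$. The matrices $U,V,\Phi,\Psi,N,L,L^{-1}$ have order and
norm $\lesssim1$, because $w_l\le e^r\lesssim1$. The same is then true of $W$
and $\Omega$, and by~\eqref{wcap} of $\Omega^{-1}$.

Run step~1 with a tolerance $\tau'$, so that its errors are $\lesssim\tau'$.
Steps~2--4 consist of a bounded number of matrix steps of the kinds described
in Section~\ref{sec2}. Their errors in $\hat C^{-1}G$ and $\hat C^{-T}H$ are
thus $\lesssim\tau'$. The computed triangular factor of $\Omega$ is exact for a
matrix within a distance $\lesssim\tau'$ of $\Omega$, so the error in
$\ln|\det\hat C|$ is also $\lesssim\tau'$. Choose $\tau'$ to be a fixed power
of $1/\kappa$ that makes all these errors at most $\frac12\kappa^{-c}$. Then
choose $c_2$ as Corollary~\ref{correc} requires.

We count the operations per block. Step~1 takes $O(m\log^2m)$, and step~2 takes
$O(m\log m+r^3)$. The exponentials take $O(r^2p)$, forming $\Omega$ takes
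$O(r^5)$, and factoring it takes $O(r^6)$. Step~4 takes $O(m\log m+r^4)$. Since
$r^6\le m$, the sum is $O(m\log^2m)$. There are fewer than $n/m$ blocks, and
$\log m=O(\log p)$. The precomputation takes $O(mr)=O(n)$ operations.
\end{proof}

\section{The Connection with Toeplitz Systems}
\label{sec6}

We state the main result for least squares problems of bounded displacement
rank. The reduction to Cauchy-like form is a variant of those
in~\cite{GKO,Pan}. We use nodes on two concentric circles because the
transformation is then a congruence, and so preserves positive definiteness.

\begin{theorem}\label{thmmain}
Let $A$ be an $n_1\times n_2$ matrix of rank $n_2$, given by matrices $G_0$ and
$H_0$ with a fixed number $\alpha_0$ of columns such that
\[
A-ZAZ^T=G_0H_0^T .
\]
Suppose that $n_1$, $\|G_0\|$, $\|H_0\|$ and $\|A^+\|$ are at most
$\kappa=2^p$. There is a deterministic algorithm which, given $G_0$, $H_0$,
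$\bb$ and $p$, computes $\tilde\bx$ and $\tilde d$ with
\[
\|\tilde\bx-A^+\bb\|\le\kappa^{-1}\|\bb\|,\qquad
\bigl|\ln\tilde d-\ln\det(A^*A)\bigr|\le\kappa^{-1}.
\]
It works with $O(p)$ bits, and uses a bounded number of FFTs of length $O(n_1)$
and $O(n_1\log^2p)$ other operations.
\end{theorem}

\begin{proof}
Since $A=\sum_kZ^kG_0H_0^T(Z^T)^k$, we have $\|A\|\lesssim1$, and $A$ or its
transpose can be applied by $2\alpha_0$ Toeplitz products. Let $n$ be the least
power of two exceeding $n_1$. Let $\hat A$ be $A$ padded with zeros to order
$n$, and put
\[
M=\hat A^*\hat A+\Pi=\diag(A^*A,\,I),\qquad\text{where}\quad\Pi=\diag(0,\,I).
\]

We first find a generator for $M$. The matrix $\hat A-Z\hat AZ^T$ differs from
the padded $G_0H_0^T$ in one row and one column, whose entries come from the
last row and column of $A$. So it equals $G'H'^T$, with factors of
$\alpha_0+2$ columns. Multiplying by $Z$ on the right, and using
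$Z^TZ=I-\be_{n-1}\be_{n-1}^T$, gives
\[
Z\hat A-\hat AZ=Z\hat A\be_{n-1}\be_{n-1}^T-G'H'^TZ .
\]
There is a similar formula for $\hat A^*$, and $Z\Pi-\Pi Z$ has a single
nonzero entry. Moreover,
\begin{align*}
Z_2M-MZ_{1/2}={}&(Z\hat A^*-\hat A^*Z)\hat A+\hat A^*(Z\hat A-\hat AZ)
+(Z\Pi-\Pi Z)\\
&+2\be_0\be_{n-1}^TM-\tfrac12M\be_0\be_{n-1}^T .
\end{align*}
Hence $Z_2M-MZ_{1/2}=G''H''^T$, where the factors have $\alpha=2\alpha_0+9$
columns and norm $\lesssim1$. They are found by a bounded number of Toeplitz
products.

Let $F=n^{-1/2}[\omega^{jk}]$ and $\Delta=\diag(\rho^j)$. We have
$FZ_1=\diag(\omega^j)F$, $\Delta^{-1}Z_2\Delta=\rho^{-1}Z_1$ and
$\Delta Z_{1/2}\Delta^{-1}=\rho Z_1$. Therefore
\[
C=F\Delta^{-1}M\Delta^{-1}F^*
\]
satisfies~\eqref{disp} with $G=F\Delta^{-1}G''$ and $H=\bar F\Delta^{-1}H''$.
The solution $A^+\bb$ consists of the first $n_2$ entries of
\begin{equation}\label{recover}
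\Delta^{-1}F^*C^{-1}F\Delta^{-1}\hat A^*\bb ,
\end{equation}
where $\bb$ is padded with zeros. Also $\det(A^*A)=2^{1-n}\det C$.

The matrix $C$ is Hermitian positive definite. The norms of $C$, $C^{-1}$, $G$
and $H$ are bounded by some fixed power $\kappa_0\ge\kappa$ of $\kappa$. Take
$\Gamma=3\kappa_0^3I$ in the bordered matrix $\cB$. Then
$\|\cB\|\le4\kappa_0^3$, and for $\bv=(\bv_1,\bv_2)$,
\[
\re\,\bv^*\cB\bv\ge\frac{\|\bv_1\|^2}{\kappa_0}
-2\kappa_0\|\bv_1\|\,\|\bv_2\|+3\kappa_0^3\|\bv_2\|^2
\ge\frac{\|\bv\|^2}{2\kappa_0}.
\]
So $(G,H)$ has margin $1/(34\kappa_0^7)$, which is at least $3/\kappa_1$ for
$\kappa_1=\kappa_0^{11}$. The computed generator has errors
$\lesssim\epsilon$. By Lemma~\ref{lemmargin}(c) it has margin $2/\kappa_1$ if
$\epsilon$ is small enough, and by~\eqref{charge} its matrix is within a
distance $\lesssim\epsilon$ of $C$.

We now apply Sections~\ref{sec4} and~\ref{sec5} with $\kappa_1$ for $\kappa$.
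This changes $p$ only by a constant factor, and $\kappa_1\ge n$. Let
$\tau=\kappa_1^{-c}$, where the constant $c$ is chosen below, and take $r$ and
$m$ from Theorem~\ref{thmsep}. There are two cases.

If $n<m^2$, use Corollary~\ref{correc} on the whole index set. Here
$\log n=O(\log p)$, so the cost is $O(n\log^2p)$.

If $n\ge m^2$, split the indices by their four leading binary digits, and then
by the four trailing binary digits of the block number. This gives a tree of
height~8 whose leaves are the 256 classes. Run {\it INVERT} on this tree with
{\it SEPARATED} at the leaves. Each of the 255 other vertices needs a bounded
number of Toeplitz products of order $n$. By Theorem~\ref{thmsep}, the leaves
are $\tau$-accurate and cost $O(n\log^2p)$.

In both cases Theorem~\ref{thmrec} or its corollary gives $P$, $Q$ and $d$ with
errors $\lesssim\tau$. We evaluate~\eqref{recover} using $C^{-1}=C(Q,P)^T$,
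which takes a bounded number of FFTs. The error in $\tilde\bx$ is then
$\lesssim\tau\|\bb\|$, and that in $\ln\tilde d$ is $\lesssim\tau$, with
constants independent of $c$. Choose $c$ large enough for Theorem~\ref{thmrec},
for Corollary~\ref{correc} and for the stated accuracy. Finally, take for
$\epsilon$ a fixed power of $1/\kappa$ that meets all the preceding conditions.
\end{proof}

For a Toeplitz matrix, $T-ZTZ^T$ is zero outside its first row and column, so
we may take $\alpha_0=2$. Scale $T$ by a power of two so that its largest entry
has modulus between $1/2$ and~$1$. Then $\|T^{-1}\|\le2\cond(T)$ and
$\|\bb\|\le n\|\bx\|$. Theorem~\ref{thmmain}, with $\kappa^2$ for $\kappa$,
gives the result announced in Section~\ref{sec1}.

\begin{corollary}\label{cormain}
Let $T$ be any $n\times n$ Toeplitz matrix, and let $p\ge2$ satisfy
$2^p\ge\max(n,\cond(T))$. Then the solution of $T\bx=\bb$ and the number
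$|\det T|$ can be computed with relative error at most $2^{-p}$ in
\[
O(n\log n+n\log^2p)
\]
operations on numbers of $O(p)$ bits.\hfill$\Box$
\end{corollary}

The gain is not an effect of counting long words at unit cost.

\begin{corollary}\label{corbit}
With random access to memory, the computation in Corollary~\ref{cormain} can be
done in $O\bigl(np(\log n+\log^2p)\bigr)$ bit operations.
\end{corollary}

\begin{proof}
Scale $\bb$ to have norm about~1. After its operands are rounded to multiples
of $\epsilon$, a convolution of length $\ell$ reduces to a bounded number of
products of integers with $O(\ell p)$ bits. These cost $O(\ell p\log(\ell p))$
bit operations~\cite{HvdH}, and the error is $\lesssim\epsilon$ as before. A
Fourier transform is a convolution between two diagonal scalings.

The algorithm has a bounded number of convolutions of length $O(n)$. The others
have length $p^{O(1)}$ and total length $O(n\log p)$. Outside the convolutions
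there are $O(n\log p)$ operations, each costing $O(p\log p)$. Our bounds for
vectors and matrices are absolute, so entries below $\epsilon$ may be set to
zero, and exponents need only $O(p)$ bits. Adding these costs gives the result.
\end{proof}

There is a converse to Corollary~\ref{cormain}. Let $f$ and $g$ be polynomials
of degree less than $n$, scaled so that the moduli of the coefficients of $f$
sum to at most $1/2$. The lower triangular Toeplitz matrix of order $4n$ with
symbol $1-z^{2n}f$ has condition number at most~3, and it maps $g+z^{2n}fg$ to
$g$. One solve therefore yields the product $fg$. Thus, for polynomial
condition number and accuracy, solving and convolution have the same cost, up
to a constant factor and an additive term $O(n(\log\log n)^2)$.

In exact arithmetic the FFTs in Theorem~\ref{thmmain} may be replaced by any
algorithm for the discrete Fourier transform. The bound announced
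in~\cite{OpenAI} would then give $O(n(\log n)^{1-10^{-13}})$ operations when
$p=O(\log n)$. Nothing else in this paper depends on that announcement.

\section{Examples}
\label{sec7}

In these examples $\kappa$ is at most a fixed power of $n$, so each computation
takes $O(n\log n)$ operations.

\medskip\noindent
{\bf Gaussian likelihood.} The covariance matrix $T$ of $n$ consecutive values
of a stationary time series is Toeplitz. If $\cond(T)\le\kappa$,
Corollary~\ref{cormain} gives the two terms $\ln\det T$ and $\bb^*T^{-1}\bb$ of
the log-likelihood, and the solution of the Yule--Walker equations.
Geoga~\cite{Geoga} obtains fast likelihoods by exploiting smoothness of the
spectral density. Here no smoothness is needed.

\medskip\noindent
{\bf Regularization.} Let $T$ be any nonzero Toeplitz matrix, possibly
singular, and let $\|T\|/\kappa\le\lambda\le\|T\|$. The matrix $A$ formed by
placing $T$ above $\lambda I$ satisfies the hypotheses of
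Theorem~\ref{thmmain}, after scaling, with $\alpha_0=3$ and a power of $\kappa$
for $\kappa$. We obtain the minimizer of
$\|T\bx-\bb\|^2+\lambda^2\|\bx\|^2$ with no assumption on $\cond(T)$.

\medskip\noindent
{\bf Related matrices.} A Hankel matrix becomes Toeplitz when its columns are
reversed. Sylvester matrices have bounded displacement rank, and so, after a
permutation, do block Toeplitz matrices with blocks of fixed order. The bound
therefore covers Pad\'e denominators, B\'ezout cofactors and moduli of
resultants, whenever the defining matrix has condition number at most $\kappa$.

\section{Conclusions}
\label{sec8}

For polynomially conditioned matrices, and well beyond that range, a Toeplitz
system can be solved to high accuracy for the price of a bounded number of
convolutions. Lemma~\ref{lemmargin} and Theorem~\ref{thmrec} allow large groups
of downdating steps to be done approximately. Lemmas~\ref{lemW} and~\ref{lemV}
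allow the groups to be coupled without forming low rank factors.

The result is asymptotic, and we report no numerical experiments. The constants
have not been optimized, and with our parameters {\it SEPARATED} is called only
for $n$ far beyond practical sizes. The working precision is a constant
multiple of the number of bits delivered, so we do not claim backward stability
in the usual fixed precision sense.

Two questions remain open. When $p$ is as large as a power of $n$, our bound is
again of order $n\log^2n$, and we do not know whether the factor $\log n$ can
be removed for exact solution, or over a general field. Also, the algorithm
eliminates in a transformed basis, and so does not produce the reflection
coefficients of $T$. It would be interesting to know whether all of them can be
found in $O(n\log n)$ operations.

\end{document}
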